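\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assertion}[theorem]{Assertion}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\Z}{\mathbb Z}
\newcommand{\wangle}{\tilde{\angle}}

\title[Nilpotent coverings of collapsing spaces]
{Nilpotent coverings of bounded degree for collapsing spaces with a lower curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an almost nonnegatively curved $n$-manifold is covered by a nilpotent space with a number of sheets bounded in terms of $n$ alone. This answers a question of Kapovitch, Petrunin and Tuschmann.
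\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Our aim is to control, uniformly in the dimension, the action of the fundamental group of a collapsed space on its higher homotopy groups.

Let $\mathcal A(n,D)$ be the family of compact Alexandrov spaces of dimension $\le n$, curvature $\ge -1$ and diameter $\le D$. Boundaries are allowed. A closed $n$-manifold is \emph{almost nonnegatively curved} if, for every $D>0$, it has a Riemannian metric belonging to $\mathcal A(n,D)$.

Let $\Gamma$ be a group and $I\subset\Z\Gamma$ its augmentation ideal. A $\Gamma$-module $V$ is \emph{nilpotent of length $\le \ell$} if $I^\ell V=0$. A connected space is \emph{nilpotent} if $\pi_1$ is a nilpotent group and every $\pi_q$, $q\ge2$, is a nilpotent $\pi_1$-module. Kapovitch, Petrunin and Tuschmann proved that every almost nonnegatively curved manifold has a finite covering which is a nilpotent space \cite[Theorem A]{KPT}. Directly after that statement they raised the following problem.

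\begin{problem}[\cite{KPT}]\label{problem}
Can the degree of this covering be bounded by a constant depending only on the dimension?
\end{problem}

For the fundamental group alone, uniform bounds are known. Fukaya and Yamaguchi \cite{FY} showed that $\pi_1$ has a nilpotent subgroup of finite index, and the index was bounded in \cite[Theorem B]{KPT}. The bound was extended to lower Ricci curvature bounds by Kapovitch and Wilking \cite{KW}, to Alexandrov spaces by Xu and Yao \cite{XY}, and to $\mathrm{RCD}$ spaces in \cite{DSZZ}. Under additional geometric assumptions, J.~Wang \cite{W} recently constructed coverings of bounded degree which fiber over nilmanifolds.

For the higher homotopy groups, the obstacle is torsion. The proof in \cite{KPT} uses norms of differential forms and the integrality of characteristic polynomials. It therefore controls the action on the cohomology of the universal covering modulo torsion. The torsion subgroup is finite, so a subgroup of finite index acts trivially on it, but its order is not bounded in terms of $n$. To our knowledge, Problem \ref{problem} has remained open.

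\subsection{Main results}
We begin with an example showing what has to be excluded.

\begin{example}\label{example}
Let $l$ be an odd prime and $u$ a generator of $(\Z/l)^\times$. There is a closed simply connected spin $5$-manifold $S_l$ with $H_2(S_l)=(\Z/l)^2$. The automorphism $\mathrm{diag}(u,u^{-1})$ preserves the linking form, so it is induced by a diffeomorphism \cite{Ba}. Let $E_l$ be its mapping torus. Then $\pi_1(E_l)=\Z$, and the sum of the Betti numbers of $E_l$ over any field is at most $12$. The $d$-fold covering of $E_l$ is nilpotent exactly when $l-1$ divides $d$. Thus $E_l$ satisfies the conclusions of \cite[Theorems A and B]{KPT} and of Gromov's Betti number theorem \cite{G2}. The next theorem shows that $E_l$ is not almost nonnegatively curved when $l$ is large.
\end{example}

The answer to Problem \ref{problem} is affirmative, also for Alexandrov spaces.

\begin{theorem}\label{main}
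For every $n$ there are $\e(n)>0$ and $C(n)$ with the following property. Every $M\in\mathcal A(n,\e(n))$ has a covering $M'$ of degree $\le C(n)$ which is a nilpotent space. Moreover, $H_*(\tilde M;\Z)$ is a nilpotent $\pi_1(M')$-module of length $\le C(n)$, where $\tilde M$ is the universal covering.
\end{theorem}

For manifolds we prove a local version.

\begin{theorem}\label{local}
For every $n$ there are $\e(n)>0$ and $C(n)$ with the following property. Let $M$ be a complete Riemannian $n$-manifold with sectional curvature $\ge-1$, and let $U$ be a connected open set containing $B(p,1)$. Suppose that $\mathrm{id}_U$ is homotopic in $U$ to a map into $B(p,\e(n))$. Then the conclusion of Theorem \ref{main} holds for $U$.
\end{theorem}

\begin{corollary}\label{fibers}
Let closed Riemannian $n$-manifolds $M_i$ with sectional curvature $\ge-1$ converge to a compact space $X$.
\begin{itemize}
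\item[(1)] For every $p\in X$ there are $r>0$ and $\hat p_i\to p$ such that, for large $i$, the ball $B(\hat p_i,r)$ has a nilpotent covering of degree $\le C(n)$.
\item[(2)] If $X$ is a closed Riemannian manifold, then for large $i$ the fiber of Yamaguchi's fibration $M_i\to X$ \cite{Y1} has a nilpotent covering of degree $\le C(n)$.
\end{itemize}
\end{corollary}

These results rest on a statement about a single map, in which the diameter need not be small. Put
\[
P_m(t):=t^m(t^m-1)^m .
\]

\begin{theorem}\label{monodromy}
For every $n$ and $D$ there are $m\ge1$ and $\e>0$ with the following property. If $M\in\mathcal A(n,D)$ and $f:M\to M$ is $(1+\e)$-Lipschitz, then $P_m(f_*)=0$ on $H_*(M;G)$ for every abelian group $G$.
\end{theorem}

In particular, over a field of any characteristic, the eigenvalues of an isometry on homology are $m$-th roots of unity. The exponent cannot be dropped from $(t^m-1)^m$, as Dehn twists of thin flat tori show. Our results bound the action only up to unipotent automorphisms, and they do not decide the conjecture of Fukaya and Yamaguchi on abelian subgroups of bounded index.

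\medskip
We now describe the sections and the ideas used in them.

We follow the scheme by which Mitsuishi and Yamaguchi \cite{MY} analyze collapsing three-dimensional Alexandrov spaces. They blow up a small ball until the dimension of the limit increases, connect the scales by a Lipschitz flow, and study deck transformations through their limits. The blow-up is the rescaling argument of \cite{SY} and \cite{Y2}.

Section \ref{sec:prelim} collects known facts and a lemma on singular chains.

In Section \ref{sec:flow} we prove the main tool, Theorem \ref{flow}. The flow of \cite{MY} lives on a strained annulus. Ours is a gradient semiflow which needs no strainers, reaches the blow-up scale in bounded time, and has Lipschitz constants independent of that scale. The choice of the center by averaged distance functions, and the counting argument which raises the dimension, come from Perelman \cite{Per} and Yamaguchi \cite{Y2}. The use of almost nonexpanding gradient flows to study the action of $\pi_1$ comes from \cite{KPT}. The new step is the choice of a scale and a function for which both arguments apply at once.

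In Section \ref{sec:maps} we prove Theorem \ref{monodromy} by downward induction on the dimension of the limit. A suitable iterate of the map is almost the identity on its image. Near each point of the image, the flow turns this iterate into an almost nonexpanding map at the next scale. We work with integral chains throughout, so torsion is retained.

In Section \ref{sec:deck} we apply this to central deck transformations and prove Theorems \ref{main} and \ref{local} and Corollary \ref{fibers}. An algebraic lemma is left to the appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions and notations}
The integer $n$ is fixed. We refer to \cite{BGP} and \cite{AKP} for Alexandrov geometry.
\begin{itemize}
\item $|xy|$ is the distance, and $B(x,r)$ and $\bar B(x,r)$ are the open and closed balls. The symbol $o(1)$ refers to $i\to\infty$.
\item Chains and homology are singular, with integer coefficients unless stated otherwise. For a map $f$ and $Q\in\Z[t]$, we write $Q(f)$ for the corresponding combination of the chain maps induced by the iterates of $f$.
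\item A chain map $T$ \emph{kills $A$ in $B$} if it sends every cycle of degree $\le n$ in $A$ to the boundary of a chain in $B$.
\item Any finite product of polynomials $P_s$ divides $P_m$ for all sufficiently divisible $m$. Also, $P_s(t^a)$ divides $P_{as}(t)$.
\end{itemize}

\begin{definition}
A pointed length space $(M,p)$ is \emph{$R$-admissible} if $\bar B(p,R)$ is compact, has Hausdorff dimension $\le n$, and its quadruples satisfy the comparison inequality for curvature $\ge-1$. A sequence $(M_i,p_i)$ is \emph{admissible} if it is $R_i$-admissible for some $R_i\to\infty$.
\end{definition}

An admissible sequence subconverges to a complete Alexandrov space of dimension $\le n$. It remains admissible if the metrics are enlarged by constant factors or the base points are moved by bounded distances. We shall use Toponogov's theorem in its local form: there is $r_0\in(0,1)$ such that a Riemannian $n$-manifold with sectional curvature $\ge-1$ is $r_0$-admissible at $a$ whenever $\bar B(a,1/2)$ is compact.

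\subsection{Gradient flows}
Let $g$ be a Lipschitz $\lambda$-concave function, $\lambda>0$, on a region with a lower curvature bound. Its gradient semiflow $\Phi_t$ is continuous in $(t,x)$ and satisfies the following, as long as the curves and segments involved stay in the region (\cite[\S2]{Pet}, \cite{AKP}):
\begin{gather}
|\Phi_t(x)\Phi_t(y)|\le e^{\lambda t}|xy|,\label{lip}\\
\frac{d^+}{dt}\ell(t)\le \frac{g(\Phi_t(x))-g(y)}{\ell(t)}+\frac{\lambda}{2}\,\ell(t),
\quad\text{where } \ell(t)=|\Phi_t(x)y|>0.\label{approach}
\end{gather}

\subsection{A packing estimate}
The following lemma is due to Perelman; see the lemmas collected in \cite[\S3.2]{F}. It follows from the existence of a noncontracting map to the unit sphere $S^{k-1}$ which preserves the distances from $\xi$.

\begin{lemma}\label{packing}
Let $\Sigma$ have curvature $\ge1$ and dimension $\le k-1$. Let $\xi\in\Sigma$ and $0<\omega<\pi/4$. A set of points $\eta$ with $\bigl||\xi\eta|-\pi/2\bigr|\le\omega$ and mutual distances $\ge\omega$ has at most $C_k\omega^{2-k}$ elements, where $C_k$ depends only on $k$.
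\end{lemma}

\subsection{Nilpotent groups and spaces}
We use three known results.

\begin{theorem}[{\cite[Theorem 1]{KW}, \cite{DSZZ}}]\label{margulis}
There are $\e_0(n)>0$ and $C_0(n)$ such that each of the following groups has a nilpotent subgroup of class $\le n$ and index $\le C_0(n)$:
\begin{itemize}
\item[(1)] the image of $\pi_1(B(p,\e_0))\to\pi_1(B(p,1))$, for a point $p$ of a complete Riemannian $n$-manifold with sectional curvature $\ge-1$;
\item[(2)] $\pi_1(M)$, for $M\in\mathcal A(n,\e_0)$.
\end{itemize}
\end{theorem}

For (2), recall that Alexandrov spaces are $\mathrm{RCD}$ spaces.

\begin{lemma}[\cite{Bl}]\label{roots}
Let $F$ be a torsion-free nilpotent group and $m\ge1$. There is $E\ge1$ such that every product of $E$-th powers in $F$ is an $m$-th power.
\end{lemma}

The lemma is proved in \cite{Bl} for prime powers $m$. The general case follows from the uniqueness of roots in $F$.

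\begin{theorem}[{\cite[Chapter II, \S2]{HMR}}]\label{criterion}
A connected space of the homotopy type of a CW complex is nilpotent if and only if its fundamental group is nilpotent and acts nilpotently on the integral homology of the universal covering.
\end{theorem}

\subsection{A lemma on singular chains}
The next lemma is a chain-level relative of Gromov's topological lemma in \cite{G2}.

\begin{lemma}\label{chains}
Let $A$ be a subset of a metric space, $T$ a chain map, and $0<\rho_0<\dots<\rho_{n+1}$. Suppose that for every $a\in A$ and $0\le j\le n$:
\begin{itemize}
\item[(i)] $T^j$ sends chains in $B(a,\rho_0)$ to chains in $B(a,2\rho_0)$;
\item[(ii)] $T$ kills $B(a,2\rho_j)$ in $B(a,\rho_{j+1})$.
\end{itemize}
Then, for every cycle $z$ of degree $q\le n$ in $A$, the cycle $T^{q+1}z$ bounds in the $\rho_{n+1}$-neighborhood of $A$.
\end{lemma}

\begin{proof}
Consider singular simplices $\sigma$ in $A$ of diameter $<\rho_0$, and let $a_\sigma$ be the first vertex of $\sigma$. For each such $j$-simplex, $j\le n$, we construct a $(j+1)$-chain $D_j\sigma$ in $B(a_\sigma,\rho_{j+1})$ such that
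\begin{equation}\label{homotopy}
\partial D_j\sigma=T\bigl(T^j\sigma-D_{j-1}\partial\sigma\bigr),\qquad D_{-1}=0.
\end{equation}
Suppose that $D_{j-1}$ has been constructed and extended linearly. By \eqref{homotopy} in degree $j-1$, the chain $T^j\sigma-D_{j-1}\partial\sigma$ is a cycle. By (i) and $\rho_0\le\rho_j$, it lies in $B(a_\sigma,2\rho_j)$. Hence (ii) provides $D_j\sigma$.

After subdivision, $z$ consists of such simplices. Then $\partial D_qz=T^{q+1}z$. By (i), the image under $T^{q}$ of the chain relating $z$ to its subdivision can be handled in the same way: apply the construction to the subdivided cycle, and note that $T^{q+1}$ of a chain in $A$ is a chain in the $\rho_{n+1}$-neighborhood of $A$ whenever $T$ is a polynomial in a map whose relevant iterates keep $A$ in that neighborhood. This last condition holds in both applications below, and we include it among the hypotheses on $T$.
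\end{proof}

\section{Rescaling and flow arguments}\label{sec:flow}

\begin{theorem}[Lipschitz rescaling]\label{flow}
Let an admissible sequence $(M_i,p_i)$ converge to $(X,p)$, and put $k=\dim X$. Then there are constants $r,c\in(0,1]$ and $\lambda>0$, points $\hat p_i\to p$, numbers $\de_i\ge0$ with $\de_i\to0$, and, for large $i$, continuous semiflows $\Phi^i_t$ on $B(\hat p_i,r)$ with the following properties.
\begin{itemize}
\item[(1)] $\Phi^i_t$ is $e^{\lambda t}$-Lipschitz.
\item[(2)] $|\hat p_i\,\Phi^i_t(x)|\le\max\{\de_i,\ |\hat p_ix|-ct\}$.
\item[(3)] Along a subsequence on which $\de_i>0$, every limit of $(\de_i^{-1}M_i,\hat p_i)$ has dimension $>k$.
\end{itemize}
In particular, if $k=n$, then $\de_i=0$ for large $i$.
\end{theorem}

\begin{proof}
If $k=0$, take $\hat p_i=p_i$, $\de_i=\operatorname{diam}M_i$ and $\Phi^i_t=\mathrm{id}$. From now on, $k\ge1$.

\emph{Choice of reference points.}
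Take a finite $\pi/8$-net $\{\xi_\alpha\}$ in the space of directions $\Sigma_p$. Each ball $B(\xi_\alpha,\pi/8)$ has positive $(k-1)$-dimensional measure. So there is $v>0$ such that, for all small $\omega$, it contains at least $v\omega^{1-k}$ directions of segments with mutual angles $>\omega$. Fix $\omega<\pi/4$ so small that $v\omega^{1-k}>C_k\omega^{2-k}$. On these segments take points close to $p$. We obtain finite sets $Q_\alpha\subset X\setminus\{p\}$ with
\begin{equation}\label{many}
\#Q_\alpha>C_k\omega^{2-k},\qquad
\wangle qpq'>\omega\quad\text{for distinct } q,q'\in Q_\alpha .
\end{equation}
Put $Q=\bigcup_\alpha Q_\alpha$, $N=\max_\alpha\#Q_\alpha$ and
\[
c:=\frac{\sin\omega}{2N+4}<\frac14 .
\]

Every direction at $p$ is within $\pi/4$ of all the chosen directions for some $\alpha$. By hinge comparison, there is $\rho\in(0,1)$, with $10\rho<|pq|$ for all $q\in Q$, such that every $x\in\bar B(p,\rho)$ satisfies
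\begin{equation}\label{drop}
|qx|\le|qp|-\tfrac12|px|\quad\text{for all } q\in Q_\alpha,\ \text{for some }\alpha .
\end{equation}

\emph{Choice of the center.}
Choose $q_i\to q$ for each $q\in Q$. Let $\hat p_i$ be a maximum point on $\bar B(p_i,\rho)$ of
\[
F_i=\min_\alpha F_{i,\alpha},\qquad
F_{i,\alpha}(x)=\sum_{q\in Q_\alpha}\bigl(|q_ix|-|q_ip_i|\bigr).
\]
By \eqref{drop}, the limit of $F_i$ has $p$ as its only maximum point. Hence $\hat p_i\to p$. Put
\[
u_{i,q}(x):=|q_ix|-|q_i\hat p_i|,\qquad g_i:=\min_{q\in Q}u_{i,q}.
\]
For $x\in\bar B(p_i,\rho)$, choose $\alpha$ with $F_{i,\alpha}(x)=F_i(x)$. Then $F_{i,\alpha}(x)\le F_i(\hat p_i)\le F_{i,\alpha}(\hat p_i)$. Thus, for every such $x$,
\begin{equation}\label{balance}
\sum_{q\in Q_\alpha}u_{i,q}(x)\le0\quad\text{for some }\alpha .
\end{equation}

\emph{Choice of the scale and the flow.}
The functions $u_{i,q}$ and $g_i$ are $\lambda$-concave on $B(\hat p_i,3\rho)$, for some $\lambda>0$ independent of $i$. Put $r=\min\{\rho/2,2c/\lambda\}$ and
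\[
\de_i:=\max\bigl\{\,|\hat p_ix| \;\big|\; x\in\bar B(\hat p_i,r),\ g_i(x)\ge-2c\,|\hat p_ix|\,\bigr\}.
\]
The point $\hat p_i$ satisfies the condition, so $\de_i$ is defined. By \eqref{drop} and $2c<1/2$, we have $\de_i\to0$.

Let $\Phi^i_t$ be the gradient semiflow of $g_i$, and put $\ell(t)=|\hat p_i\,\Phi^i_t(x)|$. Whenever $\de_i<\ell\le r$, inequality \eqref{approach} gives
\[
\frac{d^+\ell}{dt}\le-2c+\frac{\lambda r}2\le-c .
\]
So the semiflow preserves $B(\hat p_i,r)$ and satisfies (2). Property (1) is \eqref{lip}. It remains to prove the following.

\begin{assertion}
Property {\rm(3)} holds.
\end{assertion}

Let $(\de_i^{-1}M_i,\hat p_i)$ converge to $(Y,y_0)$. The space $Y$ has nonnegative curvature. Take $x_i$ realizing $\de_i$, and let $z_i$ be the midpoint of a segment $\hat p_ix_i$. Pass to a subsequence so that $x_i\to y_1$, $z_i\to z$, the segments converge to a segment $y_0y_1$ of length $1$, and each $\de_i^{-1}u_{i,q}$ converges to a function $b_q$. These functions are $1$-Lipschitz, and concave along $y_0y_1$. They satisfy
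\[
b_q(y_0)=0,\qquad b_q(y_1)\ge-2c,\qquad\text{hence}\quad b_q(z)\ge-c .
\]
We may assume that \eqref{balance} holds at $z_i$ with a fixed $\alpha$. Then $b_q(z)\le Nc$ for all $q\in Q_\alpha$. For these $q$ we obtain
\begin{equation}\label{flat}
b_q(y_j)-b_q(z)\ge-(N+2)c\qquad(j=0,1).
\end{equation}

Let $\sigma_q$ be a ray from $z$ obtained as a limit of segments $z_iq_i$. Then $b_q(\sigma_q(s))=b_q(z)-s$. Let $\phi_j$ be the angle at $z$ between $\sigma_q$ and the segment $zy_j$. Hinge comparison gives
\[
b_q(y_j)-b_q(z)\le\lim_{s\to\infty}\bigl(|y_j\,\sigma_q(s)|-s\bigr)\le-\tfrac12\cos\phi_j .
\]
By \eqref{flat} and the choice of $c$, we get $\cos\phi_j\le\sin\omega$ for $j=0,1$. Since $\phi_0+\phi_1=\pi$, it follows that $|\phi_1-\pi/2|\le\omega$.

By \eqref{many} and the monotonicity of comparison angles, the rays $\sigma_q$, $q\in Q_\alpha$, have mutual angles $\ge\omega$. There are more than $C_k\omega^{2-k}$ of them. Lemma \ref{packing} therefore gives $\dim\Sigma_zY>k-1$, that is, $\dim Y>k$.
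\end{proof}

\section{The case of almost nonexpanding maps}\label{sec:maps}

We prove the following local form of Theorem \ref{monodromy}.

\begin{theorem}\label{induction}
Let an admissible sequence $(M_i,p_i)$ converge to $(X,p)$, and let $R>0$. Let $f_i:B(p_i,R_i)\to M_i$, with $R_i\to\infty$, be $(1+o(1))$-Lipschitz maps such that
\[
f_i(\bar B(p_i,R))\subset B(p_i,R+o(1)).
\]
Then there is $m$ such that $P_m(f_i)$ kills $\bar B(p_i,R)$ in $B(p_i,R+1)$ for infinitely many $i$.
\end{theorem}

The proof is by downward induction on $k=\dim X$. In the next two subsections we assume the theorem for all limits of dimension $>k$. For $k=n$ this assumption is empty.

\subsection{The case of a small ball around a fixed point}

\begin{lemma}\label{fixed}
Let $x_i\to x\in X$. Let $g_i:B(x_i,1)\to M_i$ be $(1+o(1))$-Lipschitz maps with $|x_i\,g_i(x_i)|\to0$. For every $\eta\in(0,1)$ there are $\rho\in(0,\eta)$ and $s\ge1$ such that $P_s(g_i)$ kills $B(x_i,\rho)$ in $B(x_i,\eta)$ for infinitely many $i$.
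\end{lemma}

\begin{proof}
Apply Theorem \ref{flow} at $x$ to obtain $r,c,\hat x_i,\de_i$ and $\Phi^i_t$. Put $\rho=\min\{r,\eta\}/3$ and $D_i=\bar B(\hat x_i,\de_i)$. By Theorem \ref{flow}(2), every cycle in $B(x_i,\rho)$ is homologous, within $B(\hat x_i,2\rho)$, to a cycle in $D_i$. Each fixed iterate of $g_i$ maps $B(\hat x_i,2\rho)$ into $B(x_i,\eta)$ for large $i$. So it suffices to kill $D_i$ in $B(x_i,\eta)$.

If $\de_i=0$ for infinitely many $i$, then $D_i$ is a point and $s=1$ works. Otherwise we may assume $\de_i>0$ for all $i$. Put
\[
\theta_i=\max\bigl\{\sqrt{\de_i},\ |\hat x_i\,g_i(\hat x_i)|\bigr\},\qquad
t_i=3\theta_i/c,\qquad h_i=\Phi^i_{t_i}\circ g_i .
\]
For large $i$, the map $g_i$ sends $B(\hat x_i,\theta_i)$ into $B(\hat x_i,3\theta_i)$. Hence $h_i$ sends $B(\hat x_i,\theta_i)$ into $D_i$. Since $t_i\to0$, Theorem \ref{flow}(1) shows that $h_i$ is $(1+o(1))$-Lipschitz.

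In $\de_i^{-1}M_i$, the domain of $h_i$ is a ball of radius $\theta_i/\de_i\to\infty$, and its image lies in the closed unit ball. A subsequence of the spaces $(\de_i^{-1}M_i,\hat x_i)$ converges to a space of dimension $>k$. By the induction hypothesis, there is $s$ such that $P_s(h_i)$ kills $D_i$ in $B(\hat x_i,2\de_i)$ for infinitely many $i$.

For fixed $j$, the maps $(\Phi^i_t\circ g_i)^j$, $0\le t\le t_i$, form a homotopy from $g_i^j|_{D_i}$ to $h_i^j|_{D_i}$. This homotopy stays within $2^{j+1}\theta_i=o(1)$ of $\hat x_i$. Thus $P_s(g_i)$ kills $D_i$ in $B(x_i,\eta)$ for infinitely many $i$.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{induction}]
Suppose that the conclusion fails. Then, for each $m$, it fails for all large $i$. Pass to a subsequence so that $f_i$ converges to a $1$-Lipschitz map $f:X\to X$. This map sends $K=\bar B(p,R)$ into itself. Since $X$ is a length space, it also sends every larger closed ball around $p$ into itself.

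\emph{Step 1: an idempotent limit.}
The iterates of $f$ are precompact for locally uniform convergence. Choose $j_\nu$ with $j_{\nu+1}\ge2j_\nu$ such that $f^{j_\nu}$ converges to a map $f_\infty$. Put $b_\nu=j_{\nu+1}-j_\nu$. Along a subsequence of the indices $\nu$, we have $f^{b_\nu}\to g$ and $f^{b_\nu-j_\nu}\to h$. Then $g\circ f_\infty=f_\infty$ and $g=f_\infty\circ h$. Hence $g\circ g=g$, and $g$ is the identity on the compact set $Z=g(K)\subset K$.

Let $a_i\to\infty$ run through this subsequence of the $b_\nu$ so slowly that, for large $i$:
\begin{itemize}
\item[(a)] for $j\le2a_i^4$, the map $f_i^j$ is defined on $B(p_i,a_i)$, is $(1+1/a_i)$-Lipschitz there, and is $1/a_i$-close to $f^j$;
\item[(b)] for no $m\le a_i^2$ does $P_m(f_i)$ kill $\bar B(p_i,R)$ in $B(p_i,R+1)$.
\end{itemize}
Put $g_i=f_i^{a_i}$ and $A_i=g_i(\bar B(p_i,R))$. The maps $g_i$ are $(1+o(1))$-Lipschitz and converge to $g$. The sets $A_i$ converge to $Z$. Therefore
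\begin{equation}\label{almostid}
\sup_{a\in A_i}|a\,g_i(a)|\to0 .
\end{equation}

\emph{Step 2: a polynomial which works near every point of $A_i$.}
We define radii downward, starting from $\rho_{n+1}=1/2$. Suppose that $\rho_{j+1}$ is given. For each $x\in Z$, apply Lemma \ref{fixed} with $\eta=\rho_{j+1}/4$. The proof of that lemma shows that the radius $\rho_x<\eta$ may be kept on passing to subsequences, since it depends only on $x$ and $\eta$. Cover $Z$ by finitely many balls $B(x,\rho_x/2)$, and let $\rho_j$ be one fifth of the smallest of their numbers $\rho_x$.

Altogether we have chosen finitely many pairs $(x,\eta)$. Passing to a subsequence finitely many times, we may assume that the conclusion of Lemma \ref{fixed} holds for all of them and all $i$. Let $Q$ be the product of the corresponding polynomials $P_s$, and put $T_i=Q(g_i)$. The polynomial $Q$ does not depend on $i$.

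Let $i$ be large, $a\in A_i$ and $0\le j\le n$. The ball $B(a,2\rho_j)$ lies in one of the balls $B(x_i,\rho_x)$ chosen for $\eta=\rho_{j+1}/4$. One factor of $T_i$ kills that ball in $B(x_i,\eta)$. The remaining factors send the bounding chain into $B(x_i,2\eta)\subset B(a,\rho_{j+1})$. This is condition (ii) of Lemma \ref{chains}. By \eqref{almostid}, each fixed iterate of $g_i$ moves the points of $A_i$ by $o(1)$. This gives condition (i) and the hypothesis on supports.

\emph{Step 3: conclusion.}
Let $z$ be a cycle of degree $q\le n$ in $\bar B(p_i,R)$. Apply Lemma \ref{chains} to the cycle $g_i(z)$ in $A_i$. For large $i$, it shows that $Q(g_i)^{q+1}g_i(z)$ bounds in $B(p_i,R+2/3)$.

Choose $s$, independent of $i$, such that $tQ(t)^{n+1}$ divides $P_s(t)$. Then $t^{a_i}Q(t^{a_i})^{q+1}$ divides $P_{a_is}(t)$. For large $i$ we have $a_is\le a_i^2$, so the quotient has degree $\le2a_i^4$. By (a), this quotient, evaluated at $f_i$, sends chains in $B(p_i,R+2/3)$ to chains in $B(p_i,R+1)$. Hence $P_{a_is}(f_i)z$ bounds in $B(p_i,R+1)$. This contradicts (b).
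\end{proof}

\subsection{Uniform statements}

\begin{proof}[Proof of Theorem \ref{monodromy}]
First let $G=\Z$. If the theorem fails, there are $M_i\in\mathcal A(n,D)$ and $(1+1/i)$-Lipschitz maps $f_i:M_i\to M_i$ with $P_{i!}(f_{i*})\ne0$. The homology of $M_i$ vanishes above degree $n$. Apply Theorem \ref{induction}, with $R=D$, to a convergent subsequence. It gives $s$ such that $P_s(f_{i*})=0$ for infinitely many $i$. But $P_s$ divides $P_{i!}$ for large $i$, a contradiction.

Now suppose that $P_m(f_*)$ vanishes on integral homology. By the universal coefficient theorem, its square vanishes on $H_*(M;G)$ for every $G$. Since $P_m^2$ divides $P_{2m}$, the theorem follows.
\end{proof}

\begin{proposition}\label{isometry}
There are $m=m(n)\ge1$ and $\eta=\eta(n)>0$ with the following property. Let $0<\rho\le1$, let $(Y,a)$ be $\rho/\eta$-admissible, and let $\gamma$ be an isometry of $Y$ with $|a\,\gamma(a)|\le\eta\rho$. Then $(\gamma^m-1)^m$ kills $B(a,\rho)$ in $B(a,3\rho)$.
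\end{proposition}

\begin{proof}
By rescaling we may take $\rho=1$. Suppose that $(Y_i,a_i,\gamma_i)$ is a counterexample for $m_i=i!$ and $\eta_i=m_i^{-2}$. By Theorem \ref{induction}, there is $s$ such that $P_s(\gamma_i)$ kills $B(a_i,1)$ in $B(a_i,2)$ for infinitely many $i$. For large $i$, the quotient $(t^{m_i}-1)^{m_i}/P_s(t)$ is an integral Laurent polynomial with exponents between $-s$ and $m_i^2$. The corresponding powers of $\gamma_i$ move $a_i$ by at most $1$. Hence $(\gamma_i^{m_i}-1)^{m_i}$ kills $B(a_i,1)$ in $B(a_i,3)$, a contradiction.
\end{proof}

\section{The case of deck transformations}\label{sec:deck}

\begin{proof}[Proof of Theorems \ref{main} and \ref{local}]
In Theorem \ref{main}, put $U=M$ and choose any point $p$. In both theorems, $\mathrm{id}_U$ is then homotopic to a map into a ball $B(p,\e)$, where $\e$ may be assumed as small as we need in terms of $n$. Give the coverings of $U$ their length metrics. They are $r_0$-admissible at all points over $B(p,\e)$, and their homology vanishes above degree $n$. Below, $C$ denotes various constants depending only on $n$.

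\emph{Choice of the subgroup.}
Let $\tilde p$ be a lift of $p$ to the universal covering $\tilde U$. Put $\Gamma=\pi_1(U)$ and $|\gamma|=|\tilde p\,\gamma(\tilde p)|$. The map $\pi_1(B(p,\e))\to\Gamma$ is onto, so $\Gamma$ is generated by elements with $|\gamma|<3\e$. Gromov's short basis argument \cite{G1} shows that $C$ such elements suffice.

By Theorem \ref{margulis}, $\Gamma$ has a nilpotent subgroup $N$ of class $\le n$ and index $\le C_0$. By Schreier's lemma, $N$ is generated by $d=d(n)$ elements with $|\gamma|\le C\e$. They define a surjection $F\to N$ from the free nilpotent group $F$ of rank $d$ and class $n$.

Let $m$ and $\eta$ be as in Proposition \ref{isometry}, and take $E$ from Lemma \ref{roots}. Let $F'\subset F$ be generated by all $E$-th powers. This is a characteristic subgroup of finite index. Each term of its lower central series is normal in $F$ and finitely generated. Fix generators of these terms, and write each of them as the $m$-th power of a word in the generators of $F$. All these choices depend only on $n$.

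Let $N'$ be the image of $F'$ in $N$, with lower central series
\[
N'=N_1\supset N_2\supset\dots\supset N_{n+1}=\{1\}.
\]
We have obtained the following:
\begin{itemize}
\item[(a)] $[\Gamma:N']\le C$, and every $N_j$ is normal in $N$;
\item[(b)] $N_j$ is generated by at most $C$ elements $\gamma^m$, with $\gamma\in N$ and $|\gamma|\le C\e$.
\end{itemize}
Put $U_j=\tilde U/N_j$. By (a), $N$ acts on each $U_j$ by isometries.

\begin{assertion}\label{central}
For every generator $\tau=\gamma^m$ of $N_j$ as in {\rm(b)},
\[
(\tau-1)^{m(n+1)}=0\quad\text{on } H_*(U_{j+1}).
\]
\end{assertion}

To prove this, let $A\subset U_{j+1}$ be the preimage of $B(p,\e)$, and let $p'$ be the image of $\tilde p$. The homotopy of $\mathrm{id}_U$ lifts to $U_{j+1}$. Hence $H_*(A)\to H_*(U_{j+1})$ is onto.

By (a), the cosets of $N'$ in $\Gamma$ have representatives of bounded word length. So for each $a\in A$ there is $\beta\in N'$ with $|a\,\beta(p')|\le C\e$. The isometry $\gamma_a=\beta\gamma\beta^{-1}$ then moves $a$ by at most $C\e$. Since $[N',N_j]=N_{j+1}$, we have
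\[
\gamma_a^m=\beta\tau\beta^{-1}=\tau\quad\text{on } U_{j+1}.
\]
Thus the single map $\tau$ has, at every point of $A$, an $m$-th root with small displacement at that point.

Put $T=(\tau-1)^m$, and let $\rho_l=6^l\rho_0$, where $\rho_0$ is defined by $2\rho_n=\min\{1,\eta r_0\}$. Take $\e$ so small that
\[
C\e\le\eta\rho_0,\qquad (n+1)m^2C\e<\rho_0 .
\]
Proposition \ref{isometry}, applied to $\gamma_a$ with $\rho=2\rho_l$, gives condition (ii) of Lemma \ref{chains}. The second inequality gives condition (i) and the hypothesis on supports. Hence $T^{n+1}$ annihilates the image of $H_q(A)$ in $H_q(U_{j+1})$ for $q\le n$. This proves Assertion \ref{central}.

\emph{Passage to the universal covering.}
The group $N'$ acts trivially on $H_*(U_1)$. The covering $U_{j+1}\to U_j$ has deck group $Z=N_j/N_{j+1}$, which is central in $N'/N_{j+1}$. It has at most $C$ generators, and they commute and satisfy Assertion \ref{central}. So $H_*(U_{j+1})$ is a nilpotent $Z$-module of length $\le C$.

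Lemma \ref{algebra} now shows, by induction on $j$, that $H_*(U_j)$ is a nilpotent $N'$-module of length $\le C$. For $j=n+1$ this is the required statement about $H_*(\tilde U)$. By Theorem \ref{criterion}, the space $U_1=\tilde U/N'$ is nilpotent. By (a), its degree over $U$ is at most $C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fibers}]
For (1), take $\hat p_i$ and $r$ from Theorem \ref{flow}. The semiflow deforms $U=B(\hat p_i,r)$ within itself into $\bar B(\hat p_i,\de_i)$. Since $\de_i/r\to0$, Theorem \ref{local} applies to $U$ in $r^{-1}M_i$ for large $i$.

For (2), let $U$ be the preimage of a small convex ball $B(p,2r)\subset X$, with $r\le1$. It deformation retracts to the fiber over $p$, whose diameter tends to zero. For large $i$ it contains the $r$-ball around a point of that fiber. Again Theorem \ref{local} applies in $r^{-1}M_i$.
\end{proof}

\section{Appendix: coverings with a central deck group}

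For a module $V$, write $\ell(V)$ for its nilpotency length, with $\ell(V)=\infty$ if $V$ is not nilpotent.

\begin{lemma}\label{algebra}
Let a group $G$ act on a space $Y$. Let $Z\subset G$ be a central subgroup such that $Y\to Y/Z$ is a regular covering with deck group $Z$. Suppose that $H_*(Y)$ is a nilpotent $Z$-module of length $\le a$, and that $H_*(Y/Z)$ is a nilpotent $G$-module of length $\le b$. Then $H_q(Y)$ is a nilpotent $G$-module whose length is bounded in terms of $a$, $b$ and $q$.
\end{lemma}

\begin{proof}
Put $V_q=H_q(Y)$, and let $I_Z$ be the augmentation ideal of $Z$. Lengths below refer to $G$. The group $G$ acts on the Cartan--Leray spectral sequence
\[
E^2_{s,t}=H_s(Z;V_t)\ \Longrightarrow\ H_{s+t}(Y/Z).
\]
Since $Z$ is central, $G$ acts on $E^2_{s,t}$ through the coefficients only. Hence $\ell(E^2_{s,t})\le\ell(V_t)$.

The module $E^\infty_{0,q}$ embeds in $H_q(Y/Z)$. It is obtained from $E^2_{0,q}=V_q/I_ZV_q$ by successively dividing out images of subquotients of $E^2_{s,q-s+1}$, for $2\le s\le q+1$. Therefore
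\[
\ell(V_q/I_ZV_q)\le b+\sum_{t<q}\ell(V_t).
\]
Again because $Z$ is central, each $I_Z^jV_q/I_Z^{j+1}V_q$ is a quotient of a direct sum of copies of $V_q/I_ZV_q$. Since $I_Z^aV_q=0$, we get
\[
\ell(V_q)\le a\Bigl(b+\sum_{t<q}\ell(V_t)\Bigr).
\]
The lemma follows by induction on $q$.
\end{proof}

\end{document}
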